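# Formality theorems for Hochschild cochains and chains over an arbitrary ground ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine to which order the formality theorems for Hochschild cochains and chains hold over a commutative ring. For a smooth algebra of dimension at least two, projective over the ground ring, a formality morphism exists to order $N$ if and only if $(N-1)!$ is invertible. In characteristic $p$ every Poisson structure on a smooth algebra can be quantized modulo $h^{p+1}$. We construct a polynomial Poisson structure which cannot be quantized modulo $h^{p+2}$.

**Contents**

0. Introduction.
1. Truncated homotopy precalculi.
2. Operations on Hochschild cochains and chains.
3. Formality theorems for Hochschild cochains and chains.
4. An obstruction to formality.
5. Deformation quantization in positive characteristic.

## 0. Introduction

The objects of differential calculus and their non commutative counterparts make sense over any commutative ring $k$. Let $A\neq0$ be a smooth commutative $k$-algebra of constant relative dimension $d$. We always assume that $A$ is projective as a $k$-module. This holds for polynomial algebras, and is no restriction if $k$ is a field.

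On the classical side one has the polyvector fields $T^\bullet=\wedge^\bullet_A\operatorname{Der}_k(A)$ and the forms $\Omega^\bullet=\Omega^\bullet_{A/k}$. On the non commutative side one has the normalized Hochschild complexes $C^\bullet=C^\bullet(A,A)$ and $C_\bullet=C_\bullet(A,A)$. The Hochschild–Kostant–Rosenberg theorem holds in this generality ([L], 3.4): antisymmetrization, with no factor $1/n!$, identifies $\Omega^n$ with $HH_n(A)$ and, dually, $HH^n(A)$ with $T^n$.

Using the Gerstenhaber bracket and the Lie derivatives $L_D$ on one side, and the Schouten bracket and the usual Lie derivatives on the other, form the semidirect products
$$\mathfrak G=C^{\bullet+1}\ltimes C_{-\bullet},\qquad \mathfrak H=T^{\bullet+1}\ltimes\Omega^{-\bullet}.$$
Then $\mathfrak H$ is the cohomology of the differential graded Lie algebra $(\mathfrak G,\delta)$.

The formality theorems assert that in characteristic zero $\mathfrak G$ and $\mathfrak H$ are $L_\infty$ quasi-isomorphic. For cochains this is due to Kontsevich [K], and a $G_\infty$ version is due to Tamarkin [T1]. The statement for chains is Theorem 0.7 of Tamarkin and Tsygan [TT], where a proof is sketched. Complete proofs and stronger versions are in [Sh], [D], [DTT1], [DTT2], [W]. All of them need every integer to be invertible. Boavida de Brito and Horel [BH] suggested looking for a version in positive characteristic. We give one here, for cochains and chains together, and show that its range is optimal.

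An $L_\infty$ morphism $\mathfrak H\to\mathfrak G$ is a sequence of graded skew-symmetric multilinear maps $U_n$ of degree $1-n$ such that
$$\delta U_n(x_1,\dots,x_n)=\sum_{i<j}\pm U_{n-1}([x_i,x_j],\dots)+\sum_{\{I,J\}}\pm[U_{|I|}(x_I),U_{|J|}(x_J)].\tag{0.1}$$
The last sum is over unordered partitions of $\{1,\dots,n\}$ into two non-empty sets. These equations have no denominators. We say that $\mathfrak G$ is *formal to order $N$* if there are $U_1,\dots,U_N$ satisfying (0.1) for $n\le N$, with $U_1$ a quasi-isomorphism. We require $U$ to be a morphism of pairs "Lie algebra, module". That is, $U_n$ takes values in $C^\bullet$ if no argument is a form, takes values in $C_\bullet$ if exactly one is, and vanishes otherwise. Formality of $C^{\bullet+1}$ to order $N$ is defined in the same way.

**Theorem 0.1.**

(a) *If $(N-1)!$ is invertible in $A$, or if $d\le1$, then $\mathfrak G$ is formal to order $N$.*

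(b) *If $d\ge2$ and $(N-1)!$ is not invertible in $A$, then $C^{\bullet+1}$, and therefore $\mathfrak G$, is not formal to order $N$.*

Thus in characteristic $p$ formality holds to order $p$, however large $d$ is, and for $d\geq 2$ it fails at order $p+1$. The failure does not depend on our choice of definition:

**Theorem 0.2.** *Let $k$ be a field of positive characteristic. Then $C^{\bullet+1}$ and $T^{\bullet+1}$ are connected by a chain of quasi-isomorphisms of differential graded Lie algebras if and only if $d\le1$.*

As in [TT], we obtain the positive result from a richer structure. A *precalculus* [DTT2] is a Gerstenhaber algebra $V$ together with a graded $k$-module $M$, on which the commutative algebra $V$ acts by operators $i_a$ and the Lie algebra $V[1]$ acts by operators $L_a$, so that
$$[i_a,L_b]=i_{[a,b]},\qquad L_{ab}=L_ai_b+(-1)^{|a|}i_aL_b.\tag{0.2}$$
The pair $(T,\Omega)$ is an example. The strong homotopy version is recalled in Section 1.

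**Theorem 0.3.** *Let $p\ge5$ be a prime such that $(p-1)!$ is invertible in $k$.*

(a) *The Hochschild cochains and chains of any associative $k$-algebra form a homotopy precalculus to order $p-1$. Its Lie part consists of the Gerstenhaber bracket and the operators $L_D$, with no higher brackets.*

(b) *For $A$ as above, this homotopy precalculus is formal to order $p-1$.*

Now let us turn to deformation theory. A *quantization modulo $h^N$* of a Poisson bracket is an associative $k[h]$-bilinear product on $A[h]/(h^N)$ which deforms the product of $A$ and satisfies $a*b-b*a\equiv h\{a,b\}$ modulo $h^2$. In characteristic zero such products exist for all $N$. Theorem 0.1(b) does not by itself exclude this in characteristic $p$, but here too one can find the exact bound.

**Theorem 0.4.** *Let $p$ be a prime.*

(a) *If $(p-1)!$ is invertible in $A$, every Poisson bracket on $A$ has a quantization modulo $h^{p+1}$.*

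(b) *Over every field of characteristic $p$ there is a Poisson bracket on a polynomial algebra in finitely many variables which has no quantization modulo $h^{p+2}$.*

Let us describe the closest earlier work. Partial formality of the little discs operad over $\mathbb F_p$ was proved in [CH] and [BH]. Integrality properties of Kontsevich's coefficients, in terms of multiple zeta values, were found in [BPP]. Quantization of symplectic varieties in characteristic $p$ was studied by Bezrukavnikov and Kaledin [BK]. The behaviour of $p$-th powers in a quantized algebra, which is central there, also produces our obstructions. Non-quantizable Poisson algebras in characteristic zero were found by Mathieu [M]; they are not smooth.

Our proof of Theorem 0.3 follows Tamarkin's scheme [T1], [T2], as extended in [TT], [DTT1], [DTT2]. Its arithmetic input is an associator of Alekseev, Podkopaeva and Ševera [APS]. Formality of the operad in arities less than $p$ is not enough for Theorem 0.1, and in arity $p$ the operad is not formal. We gain one order by keeping the relations of arity $p$ while forgetting their symmetry. We gain another from the anti-involution of the Hochschild complexes, which was used to prove formality in characteristic zero by Pridham [P].

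We do not treat the cyclic differential, and we do not claim that the order in Theorem 0.3 is optimal.

## 1. Truncated homotopy precalculi

In Sections 1–3 we fix a prime $p$, put $\Lambda=\mathbb Z[1/(p-1)!]$, and assume that $k$ is a $\Lambda$-algebra. If $(p-1)!$ is only invertible in $A$, one can replace $k$ by $k\otimes\Lambda$ without changing any of our complexes.

### 1.1. A contraction and an involution

The complex $C_\bullet$ consists of projective $A$-modules and has projective homology. So it is the direct sum of $\Omega$ and a contractible complex. The same follows for $C^\bullet=\operatorname{Hom}_A(C_\bullet,A)$ and $T$. Thus $\mathfrak G$ contracts onto $\mathfrak H$.

Put
$$(\sigma D)(a_1,\dots,a_n)=-(-1)^{n(n+1)/2}D(a_n,\dots,a_1),$$
$$\sigma(a_0\otimes a_1\otimes\dots\otimes a_n)=(-1)^{n(n+1)/2}a_0\otimes a_n\otimes\dots\otimes a_1.$$
This is the reversal of words in $A[1]$, with its Koszul sign, composed with the automorphism $(-1)^{\deg}$ of $\mathfrak G$. Hence $\sigma$ preserves the bracket. It fixes the multiplication of $A$, so it commutes with $\delta$. Reversal acts trivially on antisymmetrized tensors, so $\sigma$ acts on $\mathfrak H$ as $(-1)^{\deg}$.

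For odd $p$ we contract the two eigenspaces of $\sigma$ separately. This gives a contraction commuting with $\sigma$, which we fix.

### 1.2. Homotopy precalculi

Our operads have two colours, "algebra" and "module", and no operations of arity zero. An operation has at most one input of module colour, and has one exactly when its output is of that colour. The arity is the total number of inputs. By $\Sigma$ we mean the group of permutations of the inputs of algebra colour.

Let $\mathcal G$ be the operad of precalculi. It is quadratic and is given by a distributive law, so products of Lie monomials form a basis (cf. [DTT2]). By [LV], 8.6, the same holds over $\mathbb Q$ for the Koszul dual operad. Its rewriting rules are obtained by transposition. Up to signs they have the same form as those of $\mathcal G$, with the product dual to the bracket and the bracket dual to the product. In particular, products of Lie monomials span an operad over $\mathbb Z$. Let $\mathcal C$ be the dual cooperad, with the usual suspension. There is a canonical morphism $\operatorname{Cobar}(\mathcal C)\to\mathcal G$.

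For a pair of complexes $(V,M)$ put
$$\operatorname{Def}_n=\operatorname{Hom}_\Sigma(\mathcal C(n),\operatorname{End}_{V,M}(n)).$$
As in [TT], Section 1, an element of $\operatorname{Def}_n$ is a collection of multilinear maps $\phi_{n_1,\dots,n_r}$, where $n_1+\dots+n_r=n$. Their arguments are divided into $r$ blocks. The maps are graded symmetric in the blocks and vanish on shuffles inside each block. In the *algebra part* all arguments lie in $V$. In the *module part* one argument lies in $M$; modulo shuffles, its block is an arbitrary tensor $a_1\otimes\dots\otimes a_j\otimes m$.

A *homotopy precalculus* is an algebra over $\operatorname{Cobar}(\mathcal C)$. It is given by elements $m_n\in\operatorname{Def}_n$, $n\ge2$, whose components with $r$ blocks have degree $3-n-r$, such that
$$\delta m_n+\sum_{i+j=n+1}m_i\star m_j=0.\tag{1.1}$$
Here $\star$ is the convolution pre-Lie product ([LV], 6.4). The algebra part is a $G_\infty$ structure on $V$. The components with $r=n$ form the *Lie part*, which is an $L_\infty$ algebra with an $L_\infty$ module. The Lie part of a morphism is an $L_\infty$ morphism. The words "to order $N$" mean that only operations and identities of arity at most $N$ are considered.

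Let $(V,M)$ be an ordinary precalculus. Then $\partial=[m_2,-]$ is a differential on $\operatorname{Def}$. The module part is a subcomplex and the algebra part is the quotient. We have $\partial=\partial'+\partial''$, where $\partial'$ comes from the product and from $i$ and preserves $r$, while $\partial''$ comes from the bracket and from $L$ and raises $r$ by one.

Let $\mathcal L$ be the Harrison chain complex of $V$, with $\mathcal L_j=V\otimes(V[1]^{\otimes j}/\text{shuffles})$ placed in arity $j\ge1$. Let $\mathcal R$ be the bar resolution of $M$, with $V\otimes V[1]^{\otimes j}\otimes M$ placed in arity $j+1$. With the differential $\partial'$, and up to shifts, the algebra part and the module part with $r$ blocks are
$$\operatorname{Hom}_V\bigl(S^r_V(\mathcal L[1]),V\bigr),\qquad \operatorname{Hom}_V\bigl(S^{r-1}_V(\mathcal L[1])\otimes_V\mathcal R,M\bigr).\tag{1.2}$$
The first formula is the usual one for Gerstenhaber algebras [T1]. Applied to a square zero extension $V\oplus M$, it gives the second formula for Gerstenhaber modules. Precalculi differ from Gerstenhaber modules only in the rule for $L_{ab}$. In the dual operad this rule is used only when the bracket of a product of algebra variables with a module element is expanded, and this does not occur when $\partial'$ is applied to the module part. So the second formula holds for precalculi too.

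### 1.3. The truncation

Let $p\geq5$. Define a cooperad $\mathcal C'$ as follows. For $n<p$ put $\mathcal C'(n)=\mathcal C(n)\otimes\Lambda$, and for $n>p$ put $\mathcal C'(n)=0$. Let $\mathcal C'(p)$ be the *free* $\Lambda[\Sigma]$-module $\mathcal C(p)\otimes\Lambda[\Sigma]$. Its decomposition maps are defined through the surjection $\mathcal C'(p)\to\mathcal C(p)\otimes\Lambda$. Put
$$\mathcal Q=\operatorname{Cobar}(\mathcal C').$$
The generators of $\mathcal Q$ form a projective $\Lambda[\Sigma]$-module in every arity, and there is a morphism $\mathcal Q\to\mathcal G\otimes\Lambda$.

A $\mathcal Q$-algebra is a homotopy precalculus to order $p-1$ in which (1.1) for $n=p$ holds up to homotopies, with no symmetry imposed on them. If $\delta=0$, then (1.1) holds for $n=p$ in the ordinary sense.

The usual formulas for morphisms and for homotopy transfer ([LV], Chapter 10) are sums over trees with labelled leaves, with coefficients $\pm1$. They are valid over any ring, both for $\mathcal Q$-algebras and for $L_\infty$ algebras. We use two facts.

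1. A contraction onto cohomology gives a structure $\beta=(\beta_2,\beta_3,\dots)$ on the cohomology, and a quasi-isomorphism from it to the original structure. The operation $\beta_n$ is a sum over trees whose vertices carry the $m_j$ and whose inner edges carry the contracting homotopy.
2. A structure can be transported along an *isotopy*, that is, a morphism whose linear term is the identity. The isotopy $1+\xi$, with $\xi\in\operatorname{Def}_j$ and $j\geq 2$, does not change $m_n$ for $n<j$ and changes $m_j$ by $\pm\delta\xi$. If $\delta\xi=0$, it changes $m_{j+1}$ by $\pm[m_2,\xi]$.

The second fact applies equally to morphisms from $\mathcal Q$ to any operad, with $\xi$ taking values in that operad.

## 2. Operations on Hochschild cochains and chains

In this section $p\ge5$, and operads are graded homologically. We prove Theorem 0.3(a) using two known results.

Let $\mathrm{Cyl}$ be the following topological operad. Its algebra colour is the little discs operad. An operation of module colour and arity $n$ is a cylinder carrying $n-1$ little discs and a marked point on each boundary circle, up to rotation.

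**Theorem 2.1** (Kontsevich–Soibelman). *There is a differential graded operad $\mathcal{KS}$ of natural operations, with integer coefficients, on the Hochschild cochains and chains of associative algebras. It contains the cup product, the braces, the operators $i_D$, $L_D$ and the Connes operator $B$. It is connected with the singular chains of $\mathrm{Cyl}$ by quasi-isomorphisms of operads. Under them the classes of $\smile$, $[\ ,\ ]$, $i$, $L$, $B$ correspond to the standard generators of $H_\bullet(\mathrm{Cyl})$, which is the operad of calculi.*

See [KS], Section 11; [DTT2], Section 4; and [W]. The comparison is topological, and it is worked out over an arbitrary ground ring in [Ch]. For cochains alone one only needs [MS]. Recall that a calculus is a precalculus with an operator $B$ such that $B^2=0$ and $[B,i_a]=L_a$.

**Theorem 2.2** ([APS], main theorem). *There is a Drinfeld associator with rational coefficients whose component of degree $w$ has only primes $\le w+1$ in its denominators.*

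Theorem 0.3(a) follows from the next statement.

**Proposition 2.3.** *There is a morphism $f:\mathcal Q\to\mathcal{KS}\otimes\Lambda$ which sends the binary generators to the symmetrized cup product, the Gerstenhaber bracket, $i$ and $L$, and which vanishes on the generators of the Lie part in arities $3,\dots,p-1$.*

**Lemma 2.4.** *Let $g:\mathcal P\to\mathcal P'$ be a morphism of operads over $\Lambda$. Assume that it is bijective on homology in arities $<p$ and injective on homology in arity $p$. For any $f':\mathcal Q\to\mathcal P'$ there is $f:\mathcal Q\to\mathcal P$ such that $gf$ and $f'$ agree on homology in arity two.*

*Proof.* Adjoin freely to $\mathcal P$ the shifted cone of the identity of $\mathcal P'$, an equivariantly contractible complex which maps onto $\mathcal P'$. The resulting operad retracts onto $\mathcal P$. It has the same homology as $\mathcal P$, since it is a direct sum of tensor products indexed by trees with labelled leaves, and these trees have no automorphisms. So we may assume that $g$ is surjective.

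In arities $<p$ the map $g$ is then a surjective quasi-isomorphism and the generators are projective. Hence $f'$ lifts, by induction on the arity. Let $\gamma$ be a free generator of arity $p$. The cycle $f(\delta\gamma)$ is already defined, and its image in $\mathcal P'$ is a boundary. So it is a boundary, and we take $f(\gamma)$ to be any chain which it bounds. ∎

*Proof of Proposition 2.3.*

**Step 1. A model in groupoids.** Let $\mathrm{Cyl}_0\subset\mathrm{Cyl}$ be the suboperad in which the two marked points lie on the same line along the cylinder. Its homology embeds in that of $\mathrm{Cyl}$ and contains the classes of the product, the bracket, $i$ and $L$. So there is a morphism $\mathcal G\to H_\bullet(\mathrm{Cyl}_0)$.

The exponential map identifies the cylinder with an annulus around a point, which we label $0$. Thus in both colours $\mathrm{Cyl}_0(n)$ is homotopy equivalent to the configuration space $\operatorname{Conf}_n(\mathbb C)$, and is aspherical.

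In each colour choose one binary operation whose discs are centred on the real axis (on its positive half for the module colour). Let $\Pi$ be the operad of fundamental groupoids of $\mathrm{Cyl}_0$, taken on the objects freely generated by these two operations. The normalized chains $\mathcal P$ of the nerve of $\Pi$, with coefficients in $\Lambda$, are connected with the chains of $\mathrm{Cyl}_0$ by quasi-isomorphisms of operads.

In the algebra colour, $\Pi$ is the operad of parenthesized braids. In the module colour it consists of the parenthesized braids between words beginning with $0$. Composition at the input $0$ is the usual one. At an input $i\ne0$ it is twisted, because the exponential map turns a disc centred at $z_i$ through the angle $\arg z_i$:
$$g\circ_i^{\mathrm{tw}}g'=g\circ_i\bigl(g'\,\theta^{w_i(g)}\bigr).\tag{2.1}$$
Here $\theta$ is the full twist of the inserted strands, and $w_i(g)$ is the winding number of strand $i$ around strand $0$.

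**Step 2. A graded model.** For a finite set $I$, let $\mathfrak t_I$ be the Lie ring with generators $t_{ij}=t_{ji}$ of weight one and relations
$$[t_{ij},t_{il}+t_{jl}]=0,\qquad[t_{ij},t_{lm}]=0\qquad(i,j,l,m\text{ distinct}).$$
These Lie rings form an operad: inserting $J$ at $i$ replaces $t_{il}$ by $\sum_{j\in J}t_{jl}$. In the module colour, for $i\ne0$, we twist this rule by
$$t_{0i}\mapsto\sum_{j\in J}t_{0j}+c_J,\qquad c_J=\sum_{\{j,l\}\subset J}t_{jl}.\tag{2.2}$$
The element $c_J$ commutes with the images of $\mathfrak t_I$ and $\mathfrak t_J$, so this is again a homomorphism. Associativity holds because $c_{J\circ_jJ'}$ is the sum of $c_{J'}$ and the image of $c_J$.

An associator defines a morphism of operads $\Phi$ from parenthesized braids to the groups $\exp(\widehat{\mathfrak t_I\otimes\mathbb Q})$, sending the elementary braiding to $e^{t_{12}/2}$ ([BN], [T2]). One has $\Phi(\theta)=e^{c_J}$, and the coefficient of $t_{ij}$ in the linear term of $\Phi(g)$ is the winding number of strands $i$ and $j$. Hence $\Phi$ also takes the composition (2.1) to the composition (2.2).

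We use the associator of Theorem 2.2. Every $\Phi(g)$ is a product of copies of this associator, of its inverse, and of series $e^{\pm t/2}$, evaluated on sums of generators. So its components of weight $\le p-2$ have coefficients in $\Lambda$.

Let $\operatorname{Bar}_w(I)$ be the weight $w$ part of the normalized bar complex of $U(\mathfrak t_I)$. It lies in degrees $\le w$. Let $Z_w(I)$ be its group of cycles of degree $w$. The ring $U(\mathfrak t_I)$ is an iterated semidirect product of free algebras. It is therefore free over $\mathbb Z$ and Koszul over every field. Its quadratic dual is Arnold's ring $H^\bullet(\operatorname{Conf}_I(\mathbb C))$ ([Ko], [A]). Consequently the homology of $\operatorname{Bar}_w(I)$ is $Z_w(I)$, and this is zero for $w\ge|I|$. Put
$$\mathcal P'(I)=\prod_{w\le p-2}\bigl(\operatorname{Bar}_w(I)\otimes\Lambda\bigr)\times\prod_{w\ge p-1}\bigl(\operatorname{Bar}_w(I)\otimes\mathbb Q\bigr).$$
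The shuffle product makes $\mathcal P'$ an operad, and the formula
$$[g_1|\dots|g_j]\mapsto[\Phi(g_1)-1|\dots|\Phi(g_j)-1]$$
defines a morphism of operads $\mathcal P\to\mathcal P'$.

The component of this morphism of degree $j$ and weight $j$ is dual to the cup product of $j$ winding number classes. By Arnold's theorem it identifies $H_j(\operatorname{Conf}_I(\mathbb C),\mathbb Z)$ with $Z_j(I)$. So $H_j(\mathcal P)\to H_j(\mathcal P')$ is bijective for $j\le p-2$ and injective for all $j$. In arities $<p$ there is no homology above degree $p-2$. The hypotheses of Lemma 2.4 are therefore satisfied.

The homology of $\mathcal P'$ is a suboperad of $\mathcal P'$, namely that of the cycles whose degree equals their weight. We obtain a morphism
$$\mathcal Q\to\mathcal G\otimes\Lambda\to H_\bullet(\mathcal P)\to H_\bullet(\mathcal P')\subset\mathcal P'.$$
Apply Lemma 2.4 to lift it to $\mathcal P$, and then to carry it through the quasi-isomorphisms of Step 1 and of Theorem 2.1. This gives $f:\mathcal Q\to\mathcal{KS}\otimes\Lambda$ with the required homology classes in arity two.

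**Step 3. Normalization** (cf. [DTT2]). An isotopy of arity two makes the binary operations equal to the required ones.

Suppose that the Lie part of $f$ vanishes in arities $3,\dots,n-1$, where $3\le n<p$. The Jacobi identity and the identity $[L_a,L_b]=L_{[a,b]}$ hold in $\mathcal{KS}$. So the Lie part of $f$ in arity $n$ is a cycle, of degree $2n-3$. If it is a boundary, an isotopy of arity $n$ removes it. The bounding chain can be given the required symmetry because $n!$ is invertible.

The homology of $\mathrm{Cyl}(n)$ lies in degrees $\le n-1$ in the algebra colour, and in degrees $\le n$ in the module colour. The only case left is therefore the module colour with $n=3$. There $H_3$ has the basis $BL_aL_b$, $BL_bL_a$. By skew-symmetry our class is a multiple of $BL_{[a,b]}$.

The operation $a\mapsto BL_a$ is a cycle of arity two. Since $B$ commutes with all $L_a$, its Chevalley–Eilenberg differential is $\pm BL_{[a,b]}$. So the isotopy defined by a suitable multiple of $BL$ kills our class without changing the binary operations. ∎

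## 3. Formality theorems for Hochschild cochains and chains

Let $p\ge5$, and let $\operatorname{Def}$ be the complex of Section 1.2 for the precalculus $(T,\Omega)$.

**Lemma 3.1.** *The complexes (1.2) have no cohomology in arity $n$ if $r<n<p$.*

*Proof.* For $j<p$ the first Eulerian idempotent of the symmetric group on $j$ letters has coefficients in $\Lambda$. These idempotents commute with the Hochschild boundary. In degrees $<p$ they split the projection from the Hochschild chain complex of $T$ onto $\mathcal L$ ([L], 4.5). Since $T$ is projective over $k$, the $T$-modules $\mathcal L_j$ are projective for $j<p$.

Locally on $\operatorname{Spec}A$ we have $T=A\otimes\wedge(\theta_1,\dots,\theta_d)$. By the Künneth formula its Hochschild homology is
$$\Omega\otimes\wedge(\theta_1,\dots,\theta_d)\otimes\Gamma(d\theta_1,\dots,d\theta_d),$$
where $\Gamma$ denotes the divided power algebra. Hence for $j<p$ the module $HH_j(T)$ is spanned by shuffle products of $j$ classes from $HH_1(T)$.

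Let $2\le j<p$. A cycle in $\mathcal L_j$ lifts to a Hochschild cycle, which is a boundary plus a sum of shuffle products. Projecting back, we find $H_j(\mathcal L)=0$. Also $H_1(\mathcal L)=\Omega^1_{T/k}$ is projective over $T$.

Splitting the differentials one after another, we write $\mathcal L$ as the direct sum of $\Omega^1_{T/k}$ in arity one, a contractible complex, and a complex lying in arities $\ge p$. For $r<p$ the functor $S^r_T$ is a direct summand of the tensor power, so it preserves homotopy equivalences. Thus $S^r_T(\mathcal L[1])$ is homotopy equivalent to the sum of a module in arity $r$ and a complex in arities $\ge p$. This settles the first complex.

The $T$-module $\Omega$ is locally free of rank one, generated by a volume form. So $\mathcal R$ is homotopy equivalent to $\Omega$, placed in arity one. This settles the second complex. ∎

**Lemma 3.2.** *Let $3\le n<p$. Let $\phi\in\operatorname{Def}_n$ be a cocycle whose components with $r$ blocks have degree $3-n-r$. If $n=3$, assume that the algebra part of $\phi$ is zero. Then $\phi$ is a coboundary.*

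*Proof.* Consider first the algebra part. Its component with the least number of blocks $r$ is $\partial'$-closed. If $r<n$, Lemma 3.1 allows us to remove this component by subtracting a coboundary. Repeating, we are left with $r=n$.

For $r=n$ the equation $\partial'\phi=0$ says that $\phi$ is a derivation of $T$ in each argument. The algebra $T$ is generated in degrees $0$ and $1$. The value of $\phi$ on $n$ generators has degree at most $n+(3-2n)=3-n$, so it vanishes if $n\ge4$.

We may now assume that $\phi$ lies in the module part, and the same argument reduces it to $r=n$. Then $\phi$ is a derivation in each of its $n-1$ arguments from $T$, with values in $\operatorname{End}_T(\Omega)=T$. Its value on generators has degree at most $(n-1)+(3-2n)=2-n<0$. So it vanishes. ∎

Give $(C^\bullet,C_\bullet)$ the $\mathcal Q$-algebra structure of Proposition 2.3. Let $\beta$ be the structure on $(T,\Omega)$ obtained from the contraction of Section 1.1.

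**Lemma 3.3.** *The algebra part of $\beta_3$ is zero.*

*Proof.* We work in the algebra colour. Let $\tau=-\sigma$. It acts on $T^j$ as $(-1)^j$, preserves the symmetrized cup product, and changes the sign of the bracket.

For any associative algebra, the formula for $\tau$ identifies its cochains with those of the opposite algebra. Conjugation by $\tau$ therefore defines an involution on natural operations, which reflects the planar trees describing them. For a generator $\gamma$ with $r$ blocks put
$$f^\tau(\gamma)=(-1)^{r-1}\tau f(\gamma)\tau.$$
This is another morphism of operads, and it agrees with $f$ in arity two. So in arity three $f-f^\tau$ takes values in cycles. Let $z$ be its homology class, with values in $\mathcal G(3)\otimes\Lambda$. Equation (1.1) in arity four gives $\partial z=0$.

We claim that $z=0$. The component of $z$ with $r$ blocks contains $r$ brackets, so $z_{1,1,1}=0$. Compute in a free Gerstenhaber algebra on generators $a,b,c,e$ of degree zero. We have
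$$z_3(a,b,c)=\lambda_1a[b,c]+\lambda_2b[a,c]+\lambda_3c[a,b].$$
The equation $\partial'z_3=0$ says that its Hochschild coboundary vanishes. On $(a,b,c,e)$ this coboundary equals
$$\lambda_1ab[c,e]-\lambda_2bc[a,e]+\lambda_3ce[a,b].$$
Hence $z_3=0$, and then $\partial'z_{2,1}=0$. Write
$$z_{2,1}(a,b;e)=\mu_1[a,[b,e]]+\mu_2[b,[a,e]].$$
Its Hochschild coboundary in the first block, evaluated on $(a,b,c;e)$, is
$$\mu_1\bigl(\pm[a,b][c,e]\pm[a,c][b,e]\bigr)+\mu_2\bigl(\pm[a,c][b,e]\pm[b,c][a,e]\bigr).$$
Hence $\mu_1=\mu_2=0$, which proves the claim.

Let $\beta^\tau$ be the structure transferred from $f^\tau$. By the tree formula, $\beta_3-\beta_3^\tau$ is $z$ evaluated in $T$, so it is zero. On the other hand, the contraction commutes with $\tau$, and the component of $\beta_3$ with $r$ blocks has degree $-r$. On this component
$$\beta_3^\tau=(-1)^{r-1}(-1)^r\beta_3=-\beta_3.$$
Thus $\beta_3=0$. ∎

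*Proof of Theorem 0.3(b).* Suppose that $\beta_3=\dots=\beta_{n-1}=0$, where $3\le n<p$. Equation (1.1) in arity $n+1$ gives $\partial\beta_n=0$. For $n=p-1$ this uses the generators of $\mathcal Q$ of arity $p$. By Lemmas 3.2 and 3.3, $\beta_n=\partial\xi$ with $\xi\in\operatorname{Def}_{n-1}$. An isotopy $1\pm\xi$ removes $\beta_n$. By induction we reach $\beta_3=\dots=\beta_{p-1}=0$. ∎

One more order can be gained for the Lie part.

**Proposition 3.4.** *For every prime $p$ such that $(p-1)!$ is invertible in $A$, the algebra $\mathfrak G$ is formal to order $p$. One can choose $U_1$ to induce the identity of $\mathfrak H$ and, for odd $p$, all $U_n$ to commute with $\sigma$.*

*Proof.* Let $(l_2,l_3,\dots)$ be the $L_\infty$ structure on $\mathfrak H$ transferred from $\mathfrak G$. It is enough to remove $l_3,\dots,l_p$ by isotopies. For $p=2$ there is nothing to do.

Let $p$ be odd. The operation $l_n$ has degree $2-n$ and commutes with $\sigma=(-1)^{\deg}$. So $l_n=0$ for all odd $n$. This settles $p=3$.

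Let $p\ge5$. In arities $<p$ the structure $l$ is the Lie part of $\beta$. By the proof of Theorem 0.3(b), some isotopy removes $l_3,\dots,l_{p-1}$. We must replace it by one commuting with $\sigma$. For this we use the grading derivation, in the spirit of [Ka].

Let $Q=Q_2+Q_3+\cdots$ be the coderivation of $S^{\le p-1}(\mathfrak H[1])$ defined by $l$. We know that $Q=FQ_2F^{-1}$ for an isotopy $F$. Let $E$ be the coderivation extending $x\mapsto-\deg(x)\,x$, where $\deg$ is the degree in $\mathfrak H$. Then $[E,Q_j]=(j-2)Q_j$. In particular $E$ commutes with $Q_2$, so
$$FEF^{-1}=E+\xi_2+\xi_3+\cdots$$
commutes with $Q$.

Suppose that $l_3=\dots=l_{n-1}=0$, where $n$ is even and $4\le n<p$. In arity $n$ the last commutation relation reads
$$(n-2)Q_n+[\xi_{n-1},Q_2]=0.$$
Thus $l_n$ is removed by an isotopy $1\pm\xi_{n-1}/(n-2)$. As a multilinear map on $\mathfrak H$, $\xi_{n-1}$ has the even degree $2-n$. So this isotopy commutes with $\sigma$, and the new structure again has no operations of odd arity. It is still isotopic to $l_2$ in arities $<p$, so we can continue.

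After the step $n=p-1$ we have $l_3=\dots=l_{p-1}=0$, and $l_p=0$ because $p$ is odd. All the maps used preserve the number of module arguments, so the resulting $U$ is a morphism of pairs. ∎

*Proof of Theorem 0.1(a).* Let $(N-1)!$ be invertible in $A$, and let $p$ be the least prime $\ge N$. Then $(p-1)!$ is invertible, and Proposition 3.4 applies.

Now let $d\le1$, with $k$ arbitrary. Then $T^{\bullet+1}=A[1]\oplus\operatorname{Der}(A)$ is a Lie subalgebra of $C^{\bullet+1}$, and the inclusion is a quasi-isomorphism. Define $C_\bullet\to\Omega$ by $a_0\mapsto a_0$, by $a_0\otimes a_1\mapsto a_0\,da_1$, and by zero in higher degrees. This is a surjective quasi-isomorphism of $T^{\bullet+1}$-modules.

Choose a contraction with this projection, whose homotopy takes values in the kernel. The kernel is a submodule, so all higher transferred operations vanish. ∎

## 4. An obstruction to formality

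Let $k$ be an algebraically closed field of characteristic $p$, and let $d\ge2$. Choose a closed point $o$ of $\operatorname{Spec}A$ and local coordinates $x_1,\dots,x_d\in A$ vanishing at $o$. Choose $a\in A$ with $a(o)=1$, vanishing on the other connected components, such that $v_i=a^p\,\partial/\partial x_i$ are derivations of $A$. They commute, since every derivation kills $a^p$. Put
$$x=x_1,\qquad y=x_2,\qquad\pi=v_1\wedge v_2,\qquad v_0=x^{p-1}v_2.$$
Then, for $0\le i\le d$,
$$[\pi,\pi]=0,\qquad[\pi,v_i]=0,\qquad[\pi,y^p]=0,\qquad[v_i,y^p]=0.\tag{4.1}$$

Let $\mathfrak g$ be a differential graded Lie algebra whose cohomology is identified with $T^{\bullet+1}$. We say that $\mathfrak g$ has *property* (P) if there exist:

- a Maurer–Cartan element $\mu\in h\mathfrak g[h]/(h^p)$ whose linear term represents $\pi$;
- cocycles $z,D_0,\dots,D_d$ of the differential $\delta+[\mu,-]$ on $\mathfrak g[h]/(h^p)$, which represent $y^p,v_0,\dots,v_d$ modulo $h$, and for which all $[D_i,z]$ are coboundaries.

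By (4.1), $T^{\bullet+1}$ has property (P).

**Lemma 4.1.** *The algebra $C^{\bullet+1}$ does not have property* (P).

*Proof.* Suppose that it does. Then $\mu$ is a quantization $R$ of $\pi$ modulo $h^p$, the $D_i$ are derivations of $R$ lifting $v_i$, and $z\in R$ lifts $y^p$. There are no coboundaries in $C^0$, so $D_i(z)=0$.

An idempotent of $A$ lifts to a central idempotent of $R$, and this is killed by all derivations. So we may pass to the component of $o$ and assume that $A$ is a domain.

Write $\bar u$ for the reduction of $u\in R$ modulo $h$. In characteristic $p$, any derivation $D$ of $R$ satisfies
$$D(u^p)=\sum_{j=0}^{p-1}u^jD(u)u^{p-1-j}=(\operatorname{ad}u)^{p-1}D(u)=h^{p-1}\{\bar u,-\}^{p-1}\bigl(\overline{D(u)}\bigr).\tag{4.2}$$

Let $Y$ be a lift of $y$. We show by induction that for $1\le j\le p-1$ one can write
$$z=Y^p+hu_1^p+\dots+h^{j-1}u_{j-1}^p+h^jg.$$
This is clear for $j=1$. If it holds for some $j\le p-2$, apply $D_1,\dots,D_d$. By (4.2) we get $v_i(\bar g)=0$ for $1\le i\le d$, so $d\bar g=0$. Since $A$ is smooth over a perfect field, $\bar g$ is a $p$-th power. This gives the statement for $j+1$.

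Now take $j=p-1$ and apply $D_0$. By (4.2),
$$0=\{y,-\}^{p-1}\bigl(a^px^{p-1}\bigr)+x^{p-1}v_2(\bar g).$$
Since $\{y,-\}=\pm a^{2p}\partial/\partial x$, the first term equals $\pm(p-1)!$ at $o$. The second term vanishes at $o$. This is a contradiction. ∎

*Proof of Theorem 0.1(b).* Some prime $p\le N-1$ is not invertible in $A$. Suppose that $U_1,\dots,U_{p+1}$ exist. After composing with an automorphism of $T^{\bullet+1}$, we may assume that $U_1$ induces the identity.

There is a homomorphism from $k$ to an algebraically closed field $\kappa$ of characteristic $p$ such that $A\otimes\kappa\ne0$. Extend scalars and compose with $C^\bullet(A,A)\otimes\kappa\to C^\bullet(A\otimes\kappa,A\otimes\kappa)$. This reduces us to the case $k=\kappa$. Put
$$\mu=\sum_{n=1}^{p-1}\frac{h^n}{n!}U_n(\pi,\dots,\pi),\qquad \widetilde U(w)=\sum_{n=0}^{p-1}\frac{h^n}{n!}U_{n+1}(\pi,\dots,\pi,w),$$
and let $z=\widetilde U(y^p)$ and $D_i=\widetilde U(v_i)$.

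Evaluate (0.1) on $n<p$ copies of $\pi$, followed by nothing, by $y^p$, by $v_i$, or by the pair $v_i,y^p$, and divide by $n!$. These equations have at most $p+1$ arguments. In view of (4.1), they say respectively that $\mu$ is a Maurer–Cartan element, that $z$ and $D_i$ are cocycles, and that $[D_i,z]$ is a coboundary. So $C^{\bullet+1}$ has property (P), contrary to Lemma 4.1. ∎

*Proof of Theorem 0.2.* The case $d\le1$ was treated in Section 3. Let $d\ge2$. We may extend scalars to an algebraic closure of $k$. By Lemma 4.1 it is enough to show that (P) is invariant under quasi-isomorphisms $\mathfrak g\to\mathfrak g'$. It clearly passes from $\mathfrak g$ to $\mathfrak g'$.

Conversely, every Maurer–Cartan element of $\mathfrak g'$ modulo $h^p$ is gauge equivalent to the image of one in $\mathfrak g$. This is the usual induction on powers of $h$ [GM]. It applies because the gauge action modulo $h^p$ involves only the denominators $n!$ with $n<p$.

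A gauge transformation gives an isomorphism of twisted differential graded Lie algebras which is the identity modulo $h$. The map between the twisted complexes of $\mathfrak g$ and $\mathfrak g'$ is a quasi-isomorphism, by the filtration by powers of $h$. So the classes of $z$ and $D_i$ come from $\mathfrak g$, and their brackets vanish there. ∎

## 5. Deformation quantization in positive characteristic

*Proof of Theorem 0.4(a).* Let $p=2$. Choose a Hochschild cocycle $\mu_1$ whose antisymmetrization is the Poisson bracket. The obstruction at order $h^2$ is the class of the associator of $\mu_1$. Its antisymmetrization is the left hand side of the Jacobi identity, so this class is zero.

Let $p$ be odd, let $\pi$ be the Poisson bivector, and take $U$ from Proposition 3.4. The cochains $\mu_n=U_n(\pi,\dots,\pi)/n!$, $n<p$, define a quantization modulo $h^p$. They satisfy $\sigma\mu_n=(-1)^n\mu_n$. The next obstruction is the cocycle
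$$\tfrac12\sum_{i+j=p}[\mu_i,\mu_j],$$
on which $\sigma$ acts as $-1$. Its class lies in $HH^3(A)$, where $\sigma$ acts as $+1$. So the class is zero. ∎

### 5.1. The example

Let $k$ be a field of characteristic $p$. On $k[x,y,s]$ put
$$\eta=\partial_x+x^{p-1}\partial_s,\qquad\{f,g\}=\eta(f)\,\partial_yg-\partial_yf\,\eta(g).$$
This is a Poisson bracket because $\eta$ commutes with $\partial_y$. Evaluating on the generators, one finds $\eta^p=-\partial_s$.

Choose $n\ge5$ divisible by $p$, and let $\mathfrak s=\mathfrak{sl}_n(k)$. This Lie algebra is perfect and has no non-trivial central extensions [KL]:
$$H_1(\mathfrak s,k)=H_2(\mathfrak s,k)=0.\tag{5.1}$$
It contains the identity matrix $e_0$ as a central element. Give $S(\mathfrak s)$ its linear Poisson bracket, and put
$$A=\bigl(k[x,y,s]\otimes S(\mathfrak s)\bigr)/(e_0-y^p).$$
Both $e_0$ and $y^p$ are Poisson central, so $A$ is a Poisson algebra. Eliminating $e_0$ shows that $A$ is a polynomial algebra in $n^2+1$ variables.

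Extend $e_0$ to a basis $\{e_\alpha\}$ of $\mathfrak s$. Its image is a regular sequence in $A$. It generates an ideal $J$ such that $\{J,A\}\subset J$ and
$$A/J=k[x,y,s]/(y^p).$$
Theorem 0.4(b) follows from the next two lemmas.

**Lemma 5.1.** *The Poisson algebra $A/J$ has no quantization modulo $h^{p+1}$.*

*Proof.* A Poisson central element of $A/J$ is killed by $\partial_y$ and $\eta$, hence by $\eta^p=-\partial_s$, and hence by $\partial_x$. So it lies in $k[x^p,s^p]$.

Suppose that $R$ is a quantization. For $u\in R$ we have
$$\operatorname{ad}(u^p)=(\operatorname{ad}u)^p=h^p\{\bar u,-\}^p.$$
In particular $hu^p$ is central. If $Y$ lifts $y$, then $Y^p\in hR$ and $\operatorname{ad}(Y^p)=h^p\partial_s$.

Among all elements $h^jg$ with $\operatorname{ad}(h^jg)=h^p\partial_s$, choose one with $j$ maximal. Then $1\le j\le p-1$.

If $j<p-1$, then $\bar g$ is Poisson central, so it is a linear combination of $p$-th powers. Subtracting the corresponding central elements $h^ju^p$ increases $j$, a contradiction.

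So $j=p-1$ and $\{\bar g,s\}=1$. This is impossible, since $\{\bar g,s\}=-x^{p-1}\partial_y\bar g$ is divisible by $x$. ∎

The second lemma is an algebraic analogue of the stability of a zero of a Poisson structure whose isotropy Lie algebra has no second cohomology (cf. [CF]).

**Lemma 5.2.** *If $A$ has a quantization modulo $h^{p+2}$, then $A/J$ has a quantization modulo $h^{p+1}$.*

*Proof.* Let $R$ be the reduction modulo $h^{p+1}$ of the given quantization. Like any deformation of a unital algebra, it has a unit. The commutator divided by $h$ defines an alternating bracket $\langle\ ,\ \rangle$ on $R$. This bracket lifts $\{\ ,\ \}$, is a derivation in each argument, and satisfies $[u,u']=h\langle u,u'\rangle$. It satisfies the Jacobi identity modulo $h^p$.

Choose lifts $E_\alpha\in R$ of the $e_\alpha$, and let $K=\sum RE_\alpha$ be the left ideal which they generate. Since $\{J,A\}\subset J$,
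$$\langle E_\alpha,R\rangle\subset K+hR.\tag{5.2}$$
For $1\le i\le p$ consider the condition
$$\langle E_\alpha,E_\beta\rangle\in K+h^iR\quad\text{for all }\alpha,\beta.\tag{$S_i$}$$
It holds for $i=1$.

**Step 1.** *Assume $(S_i)$. If $j\le i$ and $h^ju\in K+h^{j+1}R$, then $\bar u\in J$.*

Suppose that $h^ju\equiv h^m\sum a_\alpha E_\alpha$ modulo $h^{j+1}$, with $m<j$. Then $\sum\bar a_\alpha e_\alpha=0$. As the sequence is regular, $\bar a_\alpha=\sum_\beta\bar b_{\alpha\beta}e_\beta$ for an alternating matrix $b$. Therefore
$$\sum a_\alpha E_\alpha\in\sum_{\alpha<\beta}b_{\alpha\beta}[E_\beta,E_\alpha]+hK\subset hK+h^{i+1}R.$$
So $m$ can be increased by one. When $m=j$ we obtain $\bar u\in J$.

**Step 2.** *The lifts can be chosen so that $(S_p)$ holds.*

Assume $(S_i)$ with $i<p$, and write
$$\langle E_\alpha,E_\beta\rangle=\sum_\gamma a_{\alpha\beta}^\gamma E_\gamma+h^ic_{\alpha\beta},$$
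with $a$ and $c$ alternating in $\alpha,\beta$. The module $J/J^2$ is free over $A/J$ on the $e_\gamma$. So modulo $J$ the $\bar a^\gamma_{\alpha\beta}$ are the structure constants of $\mathfrak s$. By the Leibniz rule and (5.2),
$$\langle E_\nu,\langle E_\alpha,E_\beta\rangle\rangle\equiv h^i\sum_\gamma a_{\alpha\beta}^\gamma c_{\nu\gamma}\pmod{K+h^{i+1}R}.$$
The Jacobi identity holds modulo $h^{i+1}$. Together with Step 1, it shows that $\bar c$ defines a $2$-cocycle of $\mathfrak s$ with values in the trivial module $A/J$.

By (5.1) this cocycle is a coboundary. So there are $b_\gamma\in R$ with $\bar c_{\alpha\beta}\equiv\sum_\gamma\bar a^\gamma_{\alpha\beta}\bar b_\gamma$ modulo $J$. Put $E'_\alpha=E_\alpha+h^ib_\alpha$, and let $K'$ be the new left ideal. By (5.2),
$$\langle E'_\alpha,E'_\beta\rangle\equiv h^i\Bigl(c_{\alpha\beta}-\sum_\gamma a^\gamma_{\alpha\beta}b_\gamma\Bigr)\equiv0\pmod{K'+h^{i+1}R}.$$
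This is $(S_{i+1})$.

**Step 3.** *If $(S_p)$ holds, then $K$ is a two-sided ideal.*

Fix $u\in R$. We show by induction that $\langle E_\alpha,u\rangle\in K+h^iR$ for all $\alpha$ and all $i\le p$. For $i=1$ this is (5.2).

Let $i<p$, and write $\langle E_\alpha,u\rangle\equiv h^i\phi_\alpha$ modulo $K$. By $(S_p)$ we have $\langle E_\beta,K\rangle\subset K+h^pR$. With (5.2) this gives, modulo $K+h^{i+1}R$,
$$\langle E_\beta,\langle E_\alpha,u\rangle\rangle\equiv0,\qquad\langle\langle E_\alpha,E_\beta\rangle,u\rangle\equiv h^i\sum_\gamma a^\gamma_{\alpha\beta}\phi_\gamma.$$
By the Jacobi identity and Step 1, the linear map $\mathfrak s\to A/J$ given by $e_\gamma\mapsto\bar\phi_\gamma$ vanishes on $[\mathfrak s,\mathfrak s]=\mathfrak s$. This completes the induction.

For $i=p$ we obtain $[E_\alpha,u]=h\langle E_\alpha,u\rangle\in K$, because $h^{p+1}=0$. So $K$ is two-sided.

By Step 1 with $i=p$, the algebra $R/K$ is flat, hence free, over $k[h]/(h^{p+1})$. Its reduction modulo $h$ is $A/J$ with the induced Poisson bracket. So $R/K$ is the required quantization. ∎
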